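\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{condition}[theorem]{Condition}

\newcommand{\integers}{\mathbb{Z}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calL}{\mathcal{L}}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Random twists in every genus]{Random products of twists are
pseudo-Anosov after $O(g\log g)$ steps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Rivin showed that a long random word in the generators of the mapping
class group of a fixed surface is pseudo-Anosov. We determine, up to
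absolute constants, how this depends on the surface. A random word of
length $N$ in the Humphries or Lickorish generators in genus $g$ fails
to be pseudo-Anosov with probability at most $Cg\,e^{-cN/g},$ where $c$
and $C$ are absolute. Both the rate $1/g$ and the resulting threshold
$g\log g$ have the optimal order.

The same estimate holds for braids, and for the twists about any
filling system of curves in which each curve has a bounded number of
crossings. It extends to subgroups: past the threshold, independent
random words generate a free, purely pseudo-Anosov group.
\end{abstract}

\maketitle

\section*{Introduction}

Answering a question of Kapovich, Rivin \cite{Rivin} proved that a random
word of length $N$ in the generators of the mapping class group is
pseudo-Anosov with probability tending to $1$ as $N\to\infty.$ The
surface in that theorem is fixed. We consider the question which this
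leaves open:

\begin{quotation}
On a surface of genus $g,$ how long must a random word in the standard
generators be before it is pseudo-Anosov, and how fast does the
probability of failure decay after that?
\end{quotation}

A great deal is known for a fixed surface. Maher \cite{Maher} proved the
qualitative theorem independently. Exponential decay in $N$ was obtained
by sieve methods \cite{Rivin,Kowalski} and by geometric methods
\cite{Maher2,Sisto}. Taylor and Tiozzo \cite{TT} showed that random
subgroups are free and convex cocompact, hence purely pseudo-Anosov.
For counting in balls of an arbitrary Cayley graph, genericity is due to
Choi \cite{Choi}, and exponential genericity to Ding and Yang \cite{DY}.

The constants in these results depend on the surface, and so do the
methods. The sieve uses equidistribution in $\Sp(2g,\integers/p\integers),$
and a count of words shows that this takes at least of the order of
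$g^2/\log g$ steps. The geometric arguments start from pseudo-Anosov
elements which the walk produces with some positive probability, and
that probability is the quantity we wish to estimate.

Our results are as follows. Let $\gamma$ be a random word of length $N$
in the Humphries or the Lickorish generators of the mapping class group
of the closed surface of genus $g.$ We prove (Corollary \ref{mcgcor})
that there are \emph{absolute} constants $c,C>0$ such that, for all
$g\geq2$ and all $N,$
\[
\Prob(\gamma\text{ is not pseudo-Anosov})\leq C g\,e^{-cN/g},
\]
and we give a lower bound of the same shape. So the number of steps
needed has order exactly $g\log g,$ and the rate of decay has order
exactly $1/g.$ The same holds for braids (Corollary \ref{braidcor}).

Both are cases of Theorem \ref{mainthm}, which concerns the twists about
any filling system of curves with a bounded number of crossings on each
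curve. The twists need not generate the mapping class group, and may
all act trivially on homology. The walk need not be symmetric; for
instance, all the twists may be positive. The theorem also treats the
subgroup generated by several random words.

For the proof we give up on measuring progress in the curve graph, and
use only annular projections, whose basic properties hold with constants
independent of the surface (Section \ref{annular}). Now and then the word
twists many times about one curve while the neighbouring twists are idle.
We show that such twisting is unlikely to be undone, and exponentially
unlikely to be undone late (Section \ref{trials}). We then show that the
curves about which the twisting survives fill the surface (Section
\ref{fillproof}). To do this in the optimal time we turn filling into a
spanning problem in a vector space (Section \ref{cohomology}), where a
fixed proportion of the missing dimension is gained every $O(g)$ steps.
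A deterministic criterion (Section \ref{criterion}) finishes the proof.

Several ideas are borrowed. The use of Behrstock's inequality to propagate
large projections along a word is as in Clay, Leininger and Mangahas
\cite{CLM} and Mangahas \cite{Mangahas}. The procedure of Section
\ref{trials} is modelled on the pivotal times of Gou\"ezel \cite{Gouezel}.
Subsurface projections of random walks on a fixed surface were studied by
Sisto and Taylor \cite{ST}. The dimension count in Section \ref{fillproof}
is a version, with deletions, of Karger's argument for random sampling in
matroids \cite{Karger}.

We do not determine the constant in front of $g\log g.$ Nor do we prove
the corresponding uniform versions of the results of \cite{Rivin} on
characteristic polynomials and on free group automorphisms.

\section{Generalities on curves and annular projections}
\label{annular}

Let $\Sigma$ be a closed connected oriented surface with finitely many
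points removed (possibly none), with $\chi(\Sigma)<0.$ A \emph{curve} is
an isotopy class of essential, nonperipheral simple closed curves. Two
curves \emph{cross} if their geometric intersection number $i(\cdot,\cdot)$
is positive. A set of curves \emph{fills} if every curve crosses one of
its members. The Dehn twist about $\alpha$ is denoted by $T_\alpha.$

If $x$ crosses $\alpha,$ let $\pi_\alpha(x)$ be its projection to the arc
graph of the annular cover associated with $\alpha$ \cite{MM}. For a set
$X$ of curves, $\pi_\alpha(X)$ is the union of the projections of those
members which cross $\alpha.$ When both projections are nonempty we put
\[
d_\alpha(X,Y)=\operatorname{diam}\bigl(\pi_\alpha(X)\cup\pi_\alpha(Y)\bigr).
\]
This satisfies the triangle inequality, and
$d_{\gamma\alpha}(\gamma X,\gamma Y)=d_\alpha(X,Y)$ for every mapping
class $\gamma.$

\begin{fact}
\label{projfact}
There is a constant $M_0\geq1,$ independent of $\Sigma,$ such that the
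following hold for curves $\alpha,\beta,x,y.$
\begin{enumerate}
\item If $x,y$ cross $\alpha,$ then $d_\alpha(x,y)\leq M_0(1+i(x,y)).$
\item If $x$ crosses $\alpha,$ then $d_\alpha(x,T_\alpha^k x)\geq|k|-M_0.$
\item If $\alpha,\beta,x$ cross pairwise and $d_\beta(\alpha,x)>M_0,$ then
$d_\alpha(\beta,x)\leq M_0.$
\item Given $x,y,$ only finitely many $\alpha$ cross both and have
$d_\alpha(x,y)>M_0.$
\end{enumerate}
\end{fact}

For (1) and (2) see \cite[Section 2]{MM} and \cite[Section 2]{Mangahas}.
Statement (3) is Behrstock's inequality \cite{Behrstock}; the uniform
constant is due to Leininger, see \cite[Section 2]{Mangahas}. For (4)
see \cite[Section 5]{BBF}.

Throughout the paper we make the following assumption.

\begin{condition}
\label{standing}
$\calC=\{c_1,\dots,c_m\}$ is a nonempty filling set of distinct curves,
and $\sum_{j}i(c_l,c_j)\leq\Delta$ for every $l.$ For each $j,$ the
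mapping class $\tau_j$ is either $T_{c_j}$ or, if $c_j$ bounds a twice
punctured disc, possibly the half twist in that disc.
\end{condition}

Here $\Delta$ is a positive integer, and \emph{all constants below depend
only on $\Delta.$} Two indices are \emph{neighbours} if the corresponding
curves cross. Each index has at least one and at most $\Delta$ neighbours.
Note that $\tau_j$ fixes every curve which does not cross $c_j,$ that
$\tau_j$ commutes with $\tau_l$ unless $j,l$ are neighbours, and that
$\tau_j^2$ is $T_{c_j}$ or $T_{c_j}^2.$

\begin{definition}
A \emph{frame} is the image $\gamma\calC$ of the indexed set $\calC$ under
a mapping class $\gamma.$
\end{definition}

A frame has nonempty projection to every annulus. Put $M=M_0(2+\Delta).$

\begin{lemma}
\label{framelem}
Let $X$ be a frame. Then $d_\alpha(X,X)\leq M$ for all $\alpha.$ If
$\alpha,\beta$ cross and $d_\beta(\alpha,X)>M,$ then
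$d_\alpha(\beta,X)\leq M.$
\end{lemma}

\begin{proof}
By Fact \ref{projfact}(1), every projection of $X$ has diameter at most
$M-M_0.$ For the second statement choose $x\in X$ crossing $\beta.$ Then
$d_\beta(\alpha,x)>M_0,$ so $x$ crosses $\alpha$ by (1), and
$d_\alpha(\beta,x)\leq M_0$ by (3). Hence $d_\alpha(\beta,X)\leq M.$
\end{proof}

\section{Filling via linear algebra}
\label{cohomology}

Fix a complete hyperbolic metric of finite area on $\Sigma,$ and
represent curves by geodesics. Let $\calL$ be the flat bundle with fibre
$\mathfrak{sl}(2,\reals)$ given by the adjoint action of the holonomy, and
let $H=H^1(\Sigma;\calL).$ The other cohomology groups vanish, so
$\dim H=3|\chi(\Sigma)|.$ The complementary regions of $\calC$ are discs
and once punctured discs, so $|\chi(\Sigma)|$ is at most the number of
crossings of $\calC.$ Therefore
\begin{equation}
\label{dimH}
\dim H\leq 2\Delta m.
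\end{equation}

The \emph{star} of an index $j$ consists of $j$ and its neighbours. For a
frame $X=\gamma\calC,$ let $G_j(X)$ be the union of the geodesics
$\gamma c_l$ with $l$ in the star of $j.$ Let $A_j(X)\subseteq H^*$ be the
annihilator of the kernel of the restriction map
$H\to H^1(G_j(X);\calL).$

\begin{lemma}
\label{spanlem}
For every frame $X,$ the spaces $A_1(X),\dots,A_m(X)$ span $H^*.$
\end{lemma}

\begin{proof}
Write $X=\{x_1,\dots,x_m\}.$ Let $\omega$ be a closed $\calL$-valued
$1$-form whose class vanishes on each $G_j(X);$ we must show that its
class is zero. For each $j$ there is a continuous section $\sigma_j$ over
$G_j(X)$ whose derivative along each of the geodesics is $\omega.$

If $j,l$ are neighbours, then $\sigma_j-\sigma_l$ is defined and parallel
on $x_j\cup x_l.$ The holonomy of this connected graph contains two
hyperbolic elements with different axes, so it fixes no nonzero vector of
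$\mathfrak{sl}(2,\reals).$ Thus $\sigma_j=\sigma_l$ on $x_j\cup x_l.$ It
follows that the sections $\sigma_j|_{x_j}$ fit together to give a
primitive of $\omega$ on $x_1\cup\dots\cup x_m.$ Since $X$ fills, this
graph is connected and its fundamental group surjects onto
$\pi_1(\Sigma).$ So the class of $\omega$ is zero.
\end{proof}

\begin{lemma}
\label{twistclass}
For every curve $\alpha$ there is a nonzero $z_\alpha\in H$ which is
annihilated by $A_j(X)$ whenever $\alpha$ crosses none of the curves in
$G_j(X).$
\end{lemma}

\begin{proof}
Take the class of the infinitesimal Fenchel--Nielsen twist about $\alpha.$
It is nonzero because the twist is a coordinate on Teichm\"uller space,
and it has representatives supported in arbitrarily thin collars of
$\alpha$ (see \cite{Goldman}). Each curve in $G_j(X)$ crosses another
one. So if $\alpha$ crosses none of them, it is not one of them, and
its geodesic is disjoint from $G_j(X).$ Then $z_\alpha$ restricts to zero
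on $G_j(X).$
\end{proof}

\section{A criterion for being pseudo-Anosov}
\label{criterion}

Let $(X_s)_{s\in\integers}$ be a sequence of frames, and let $\rho$ be a
positive integer. We consider the following properties of a time $s.$

\begin{condition}
\label{localcond}
\leavevmode
\begin{enumerate}
\item[(a$^+$)] $d_\alpha(X_u,X_v)\leq2M$ for all $\alpha\in X_s$ and all
$u,v\in[s+\rho,s+4\rho].$
\item[(a$^-$)] $d_\alpha(X_u,X_v)\leq2M$ for all $\alpha\in X_s$ and all
$u,v\in[s-4\rho,s-\rho].$
\item[(b)] The curves $\beta\in X_s\cup\dots\cup X_{s+\rho}$ with
$d_\beta(X_{s-\rho},X_{s+2\rho})>19M$ fill.
\end{enumerate}
\end{condition}

\begin{theorem}
\label{critthm}
Suppose that Condition \ref{localcond} holds for every $s,$ and that
$X_{s+t}=\gamma X_s$ for all $s,$ where $t\geq3\rho.$ Then $\gamma$ is
pseudo-Anosov.
\end{theorem}

\begin{proof}
We first show that for every $s$ and every $\alpha\in X_s,$
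\begin{equation}
\label{global}
\begin{aligned}
d_\alpha(X_{s+\rho},X_v)&\leq3M\qquad(v\geq s+\rho),\\
d_\alpha(X_{s-\rho},X_v)&\leq3M\qquad(v\leq s-\rho).
\end{aligned}
\end{equation}
The hypotheses are symmetric under reversal of time, so it is enough to
prove the first line. We use induction on $v-s,$ for all $s$ and $\alpha$
at once. If $v\leq s+4\rho,$ apply (a$^+$). Otherwise (b), at time
$s+\rho,$ gives $u\in[s+\rho,s+2\rho]$ and a curve $\beta\in X_u$ which
crosses $\alpha$ and has $d_\beta(X_s,X_{s+3\rho})>19M.$ The induction
hypothesis, applied twice to $\beta,$ gives
$d_\beta(X_{s+3\rho},X_v)\leq6M.$ Also $d_\beta(\alpha,X_s)\leq M.$ Hence
$d_\beta(\alpha,X_v)>12M,$ and Lemma \ref{framelem} gives
$d_\alpha(\beta,X_v)\leq M.$ Finally
$d_\alpha(X_{s+\rho},\beta)\leq2M$ by (a$^+$). This proves \eqref{global}.

By the Nielsen--Thurston classification, it remains to show that no
positive power of $\gamma$ fixes a curve. Suppose one does. Replacing
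$\gamma$ by that power, and $t$ by the corresponding multiple, we may
assume that $\gamma x=x$ for a curve $x.$ By (b) at time $0,$ there is a
curve $\beta\in X_0\cup\dots\cup X_\rho$ which crosses $x$ and satisfies
\begin{equation}
\label{big}
d_\beta(X_{-\rho},X_{2\rho})>19M.
\end{equation}
By \eqref{global},
\begin{equation}
\label{tails}
d_\beta(X_u,X_v)\leq6M\quad\text{if $u,v\geq2\rho$ or if $u,v\leq-\rho.$}
\end{equation}
One of $d_\beta(x,X_{-\rho})$ and $d_\beta(x,X_{2\rho})$ exceeds $9M.$
Therefore
\[
d_{\gamma^{-r}\beta}(x,X_0)=d_\beta(x,X_{rt})>3M
\]
either for all $r\geq1$ or for all $r\leq-1.$ By Fact \ref{projfact}(4),
applied to $x$ and each curve of $X_0,$ the curves $\gamma^{-r}\beta$
cannot all be distinct. So $\gamma^r\beta=\beta$ for some $r\geq1.$
Applying $\gamma^r$ to \eqref{big} gives
$d_\beta(X_{rt-\rho},X_{rt+2\rho})>19M,$ which contradicts \eqref{tails}.
\end{proof}

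\section{Random products of twists}
\label{products}

Fix arbitrary numbers $p_1,\dots,p_m\in[0,1].$ A \emph{random letter} is
obtained by choosing $j$ uniformly in $\{1,\dots,m\},$ and then taking
$\tau_j$ with probability $p_j$ and $\tau_j^{-1}$ otherwise. A
\emph{random word of length $N$} is a product of $N$ independent random
letters. The main theorem is the following.

\begin{theorem}
\label{mainthm}
For every $\Delta$ there are $c,C>0$ such that the following hold for
every surface and system of twists satisfying Condition \ref{standing},
and for all $N\geq1.$
\begin{enumerate}
\item A random word of length $N$ fails to be pseudo-Anosov with
probability at most $Cm\,e^{-cN/m}.$
\item More generally, outside an event of probability at most
$Cnm\,e^{-cN/m},$ any $n$ independent random words of length $N$ freely
generate a group all of whose nontrivial elements are pseudo-Anosov.
\item If $m\geq2\Delta,$ a random word of length $N$ fixes one of the
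curves $c_j$ with probability at least $\mu/(1+\mu),$ where
$\mu=\Delta^{-2}m\,e^{-2\Delta N/m}.$
\end{enumerate}
\end{theorem}

It is convenient to let the different twists occur independently of each
other. Fix $\nu\in[1,2].$ A \emph{slot} consists of $m$ independent Poisson
processes of intensity $\nu$ on $[0,1],$ one for each index, with an
independent random sign attached to each point. The law of the sign may
depend on the index and on the slot. A point of index $j$ is read as
the letter $\tau_j^{\pm1},$ and the \emph{word of the slot} is the product
of its letters in order. The inverse of the word of a slot is again the
word of a slot, with the laws of the signs reversed.

Take independent slots indexed by $\integers,$ with words $w_s,$ and define
\begin{equation}
\label{frames}
\gamma_0=1,\qquad\gamma_s=\gamma_{s-1}w_s,\qquad X_s=\gamma_s\calC.
\end{equation}
We will use two estimates, which are proved in Sections \ref{trials}
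and \ref{fillproof}.

\begin{theorem}
\label{stabthm}
There is $\theta>1$ such that, for every $\alpha\in X_0$ and all integers
$u,v\geq\rho\geq1,$
\[
\Prob\bigl(d_\alpha(X_u,X_v)>2M\bigr)\leq4\theta^{-\rho}.
\]
\end{theorem}

\begin{theorem}
\label{fillthm}
There are $c_1,C_1>0$ such that, for every $\rho\geq1,$ property
\textup{(b)} fails at time $0$ with probability at most
$C_1m\,e^{-c_1\rho}.$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Part (1) follows from (2) with $n=1.$ To prove (2), put
$t=\lfloor N/m\rfloor.$ By enlarging $C$ we may assume $t\geq4.$ Let
$\rho=\lfloor t/4\rfloor$ and $\nu=N/(mt).$ Let $f_1,\dots,f_n$ be
independent, each the product of the words of $t$ independent slots with
sign probabilities $p_j.$ The number of letters of $f_i$ is Poisson with
mean $N,$ and so equals $N$ with probability at least $1/(3\sqrt N).$
Conditioned on that event, $f_i$ is a random word of length $N.$

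Regard each $f_i^{\pm1}$ as a string of $t$ slots. Consider the strings
$ff',$ where $f,f'$ are among the symbols $f_i^{\pm1}$ and $f'\neq f^{-1}.$
Any $4\rho$ consecutive slots of such a string are independent. (When
$f=f',$ this is because $4\rho\leq t.$) Each of the properties (a$^+$),
(a$^-$), (b) at a given time depends on at most $4\rho$ consecutive slots.
Say that the string is \emph{good} if each property holds at every time
for which the slots it depends on lie in the string.

Apply Theorem \ref{stabthm} to (a$^+$), the same theorem with time reversed
to (a$^-$), and Theorem \ref{fillthm} to (b). A union bound shows that a
given string fails to be good with probability $O(mt^3e^{-c_2t})$ for some
$c_2>0.$ The string involves at most two of the $f_i,$ so conditioning on
the numbers of letters multiplies this bound by at most $9N\leq18mt.$ Thus,
for $n$ independent random words of length $N,$ all the strings are good
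outside an event of probability
\[
P=O(n^2m^2t^4e^{-c_2t}).
\]
Since $P\leq\sqrt P,$ we have $P\leq Cnm\,e^{-cN/m}$ for suitable $c,C.$

Suppose that all the strings are good, and let $\gamma$ be given by a
nonempty cyclically reduced word in the $f_i^{\pm1}.$ Repeat its slots
periodically, and define frames by \eqref{frames}. Any $4\rho$ consecutive
slots lie in one of the strings $ff',$ so Condition \ref{localcond} holds
at all times. By Theorem \ref{critthm}, $\gamma$ is pseudo-Anosov. Every
nontrivial element of a free group is conjugate to a cyclically reduced
word, so (2) follows.

For (3), let $E_j$ be the event that no letter of the word has an index
which is a neighbour of $j.$ On $E_j$ the word fixes $c_j,$ and
\[
\Prob(E_j)\geq(1-\Delta/m)^N\geq e^{-2\Delta N/m}.
\]
We can choose greedily at least $m/\Delta^2$ indices whose sets of
neighbours are pairwise disjoint. For two of them,
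$\Prob(E_j\cap E_l)\leq\Prob(E_j)\Prob(E_l),$ because
$1-a-b\leq(1-a)(1-b)$ for $a,b\geq0.$ Let $Z$ be the number of chosen
indices $j$ for which $E_j$ occurs. Then $\Exp Z\geq\mu$ and
$\Exp Z^2\leq\Exp Z+(\Exp Z)^2,$ so
$\Prob(Z>0)\geq(\Exp Z)^2/\Exp Z^2\geq\mu/(1+\mu).$
\end{proof}

\section{The mapping class group and the braid group}
\label{mcg}

The mapping class group of the closed surface of genus $g\geq2$ is
generated by the Dehn twists about the $2g+1$ Humphries curves, and also
by those about the $3g-1$ Lickorish curves \cite[Chapter 4]{FM}. Both
systems satisfy Condition \ref{standing} with $\Delta=3.$ Theorem
\ref{mainthm} therefore gives:

\begin{corollary}
\label{mcgcor}
Let $P(g,N)$ be the proportion of words of length $N$ in the Humphries
generators and their inverses which are not pseudo-Anosov. There are
absolute constants $c,C>0$ such that, for all $N\geq1,$
\[
c\min\bigl(1,\,g\,e^{-CN/g}\bigr)\leq P(g,N)\leq Cg\,e^{-cN/g},
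\]
the upper bound for $g\geq2$ and the lower bound for $g\geq3.$ As
$g\to\infty,$
\[
P(g,N)\to1\ \text{ if }N\leq c\,g\log g,\qquad
P(g,N)\to0\ \text{ if }N\geq C\,g\log g.
\]
The same holds for the Lickorish generators, and for positive words in
either set.
\end{corollary}

A braid on $b\geq3$ strands determines a mapping class of the sphere with
$b+1$ punctures, and is called pseudo-Anosov if that class is. The Artin
generators are the half twists associated with $b-1$ curves. These fill,
consecutive ones meet twice, and the others are disjoint. So Condition
\ref{standing} holds with $\Delta=4.$

\begin{corollary}
\label{braidcor}
The conclusions of Corollary \ref{mcgcor} hold for words in the Artin
generators of the braid group on $b$ strands, with $b$ in place of $g$
(the upper bound for $b\geq3,$ the lower bound for $b\geq9$).
\end{corollary}

\section{Twisting which is not undone}
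\label{trials}

We return to the setting of \eqref{frames}. Put $q=\Delta+1,$ and fix an
integer $K$ so large that
\begin{equation}
\label{eta}
\eta:=\frac{2(41M+1)}{K}\leq\min\Bigl(\frac1{40},\frac1{8q}\Bigr).
\end{equation}

\subsection{Boxes}
For each slot $s$ and index $j,$ fix a sign which has probability at least
$1/2.$ For $1\leq k\leq K,$ consider the event that slot $s$ contains
exactly $2k$ letters of index $j,$ all with that sign. It has probability
at least $\delta:=e^{-2}4^{-K}/(2K)!.$ Using an extra independent random
variable attached to $(s,j),$ choose a subevent of probability exactly
$\delta.$ On this subevent we say that $(s,j)$ is \emph{marked, with
exponent $k.$} The data attached to different pairs $(s,j)$ are
independent, and the exponent of a marked pair is uniform on
$\{1,\dots,K\}.$

\begin{definition}
The pair $(s,j)$ is a \emph{box} if it is marked and slot $s$ contains no
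letter whose index is a neighbour of $j.$ The \emph{curve of the box} is
$\gamma_{s-1}c_j.$
\end{definition}

Each pair is a box with probability at least
$\epsilon:=K\delta e^{-2\Delta}.$ For a box with exponent $k,$
\begin{equation}
\label{boxword}
w_s=w'\tau_j^{\pm2k},
\end{equation}
where $w'$ is the product of the other letters of the slot. In particular
$w_s$ fixes $c_j,$ so the curve of the box is also $\gamma_sc_j\in X_s.$
The positions of the $2k$ letters inside the slot do not matter, and we
discard them. Given that $(s,j)$ is a box, and given the data attached to
all other pairs, $k$ is still uniform.

\subsection{Searches and trials}
Fix a time $h,$ the \emph{horizon}, and two frames $Y_1=X_{h_1},$
$Y_2=X_{h_2}$ with $h_1,h_2\geq h.$

A \emph{search} from a curve $\alpha,$ starting at time $r\leq h,$ runs as
follows. For $u=r+1,\dots,h$ in turn, let $j(u)$ be the least index such
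that $\gamma_{u-1}c_{j(u)}$ crosses $\alpha.$ It exists because frames
fill. The search ends at the first $u$ for which $(u,j(u))$ is a box, and
is said to \emph{find} that box. If there is no such $u,$ the search is
\emph{exhausted}, and ends at time $h.$

Suppose that $\alpha$ is determined by the slots up to $r.$ Then $j(u)$ is
determined by the slots before $u.$ So, given the slots up to $r,$ the
duration $W$ of the search is dominated by a geometric random variable
with parameter $\epsilon.$ We fix $\theta>1,$ depending only on
$\epsilon,$ such that for every search
\begin{equation}
\label{searchbound}
\Exp\bigl[\theta^W\bigm|\text{slots up to }r\bigr]\leq2.
\end{equation}

Now let $B=(s,j)$ be a box with curve $\alpha,$ and let $s\leq r\leq h.$
Let $x$ be a frame, or a curve crossing $\alpha,$ which is determined by
the slots before $s.$ The \emph{trial of $B$ against $x,$ starting at time
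$r,$} is defined by downward induction on $s.$ It consists of at most two
rounds, the first of which starts at time $r.$ A round runs as follows.
\begin{enumerate}
\item Search from $\alpha.$
\item If the search is exhausted, test whether $d_\alpha(x,Y_i)>20M$ for
both $i=1,2.$ If so, the trial \emph{succeeds}. If not, it \emph{fails} at
time $h.$
\item If the search finds a box $B'$ in slot $u,$ with curve $\beta,$ test
whether $d_\alpha(x,\beta)>20M.$ If not, the trial fails at time $u.$ If so,
run the trial of $B'$ against $\alpha,$ starting at time $u.$
\item If that subtrial succeeds, the trial succeeds. If it fails at time
$u',$ then in the first round we start the second round at time $u',$ and
in the second round the trial fails at time $u'.$
\end{enumerate}
Let $F$ be the time of failure, with $F=\infty$ for a successful trial.
For $u<h,$ the event $F=u$ is determined by the slots up to $u.$

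\begin{lemma}
\label{successlem}
If the trial succeeds, then $d_\alpha(x,Y_i)>19M$ for $i=1,2.$
\end{lemma}

\begin{proof}
This is clear if it succeeds in step (2). Otherwise
$d_\alpha(x,\beta)>20M,$ and by induction $d_\beta(\alpha,Y_i)>19M.$ Lemma
\ref{framelem} gives $d_\alpha(\beta,Y_i)\leq M,$ and the claim follows.
\end{proof}

\begin{lemma}
\label{faillem}
Condition on $B$ being a box, and on all the data in the slots up to $r$
except the exponent of $B.$ Then
\[
\Exp\bigl[\theta^{F-r};\,F<\infty\bigr]\leq4\eta.
\]
\end{lemma}

\begin{proof}
We use downward induction on $s.$ Let $k$ be the exponent of $B.$ Consider
the \emph{untested run}, in which the two rounds are carried out as if
every test involving $x$ were passed. The subtrials keep their own tests.

Apply $\gamma_s^{-1}$ to all the curves and frames in the untested run.
Then $\alpha$ becomes $c_j,$ and every other curve or frame in it becomes a
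function of the slots after $s.$ So the untested run does not depend on
$k.$ Neither does $y'=\gamma_s^{-1}y,$ for any curve or frame $y$ with
which $x$ would be compared in either round.

On the other hand, by \eqref{boxword} we have
$\gamma_s^{-1}x=\tau_j^{\mp2k}x',$ where $x'$ does not depend on $k.$ The
comparison with $y$ fails when $d_{c_j}(\tau_j^{\mp2k}x',y')\leq20M.$ If
this happens for two values $k,k',$ then $|k-k'|\leq41M$ by Fact
\ref{projfact}(2). There are at most two comparisons in a round. Thus, given
all the data except $k,$ the test in a given round of the untested run
fails with probability at most $\eta.$

The trial can fail in three ways: at the first test; at the second test,
after the first subtrial has failed; or because both subtrials fail. We
estimate the contribution of each to the expectation. First average over
$k,$ which gives a factor $\eta$ in the first two cases. Then condition
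successively at the times when the searches and subtrials of the untested
run begin. Each search contributes a factor at most $2,$ by
\eqref{searchbound}; one which starts at time $h$ has duration zero. Each
failed subtrial contributes a factor at most $4\eta,$ by induction, since
finding a box does not reveal its exponent. The total is at most
\[
2\eta+(2\cdot4\eta)(2\eta)+(2\cdot4\eta)^2=2\eta+80\eta^2\leq4\eta.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{stabthm}}
Take $h=\rho,$ $Y_1=X_u$ and $Y_2=X_v.$ Search from $\alpha,$ starting at
time $0.$ When a box is found, run its trial against $\alpha.$ If the trial
fails, search from $\alpha$ again, starting at the time of failure.
Continue until a trial succeeds or a search is exhausted.

Suppose that the trial of a box with curve $\beta$ succeeds. By Lemma
\ref{successlem}, $d_\beta(\alpha,Y_i)>19M,$ so
$d_\alpha(\beta,Y_i)\leq M$ for $i=1,2.$ Hence $d_\alpha(X_u,X_v)\leq2M.$

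Otherwise the process consists of some number $l\geq0$ of searches each
followed by a failed trial, and then an exhausted search. Its total duration
is exactly $\rho.$ If $P$ is the probability of this alternative, then
\eqref{searchbound} and Lemma \ref{faillem} give
\[
\theta^\rho P\leq\sum_{l\geq0}2\,(8\eta)^l\leq4.
\]
This proves Theorem \ref{stabthm}.\qed

\section{The twisted curves fill}
\label{fillproof}

Take $h=2\rho$ and $Y_1=Y_2=X_{2\rho}.$ Let
$\ell=\lfloor\rho/q\rfloor.$ For $1\leq i\leq\ell,$ \emph{stage $i$}
consists of the slots $q(i-1)+1,\dots,qi.$

\subsection{Clusters}
For each $j,$ list the star of $j$ as $a_1,\dots,a_q,$ repeating $j$ if
necessary. We say that stage $i$ has a \emph{cluster} at $j$ if the $q$
pairs $(q(i-1)+l,\,a_l)$ are marked, and no other letter of the stage has
an index which lies in the star or is a neighbour of an index in the star.
This event depends only on stage $i.$ It involves at most $q^2$ indices, so
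its probability is at least
\[
\epsilon_1:=(K\delta)^qe^{-2q^3}.
\]
The $q$ marked pairs of a cluster are boxes, and the event puts no
condition on their exponents.

\begin{lemma}
\label{clusterlem}
Suppose that stage $i$ has a cluster at $j,$ and that a curve $\alpha$
crosses none of the curves of its boxes. Then $A_j(X_{q(i-1)})$ annihilates
$z_\alpha.$
\end{lemma}

\begin{proof}
Put $\gamma=\gamma_{q(i-1)}.$ The letters of the stage which are not in the
cluster commute with each $\tau_{a_l}$ and fix each $c_{a_l}.$ So the curve
of the $l$-th box is
\[
\gamma\,\tau_{a_1}^{e_1}\cdots\tau_{a_{l-1}}^{e_{l-1}}\,c_{a_l}
\]
for some integers $e_1,\dots,e_{l-1}.$ If $\gamma^{-1}\alpha$ crosses none of
$c_{a_1},\dots,c_{a_{l-1}},$ it is fixed by
$\tau_{a_1},\dots,\tau_{a_{l-1}},$ and the hypothesis then says that it
does not cross $c_{a_l}.$ By induction, $\alpha$ crosses none of the curves
$\gamma c_{a_l}.$ Now apply Lemma \ref{twistclass}.
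\end{proof}

For each box of a cluster in stage $i,$ run its trial against $X_{-\rho},$
starting at time $qi.$ The \emph{failure time} $F$ of the cluster is the
least of the $q$ failure times, and the cluster \emph{survives} if
$F=\infty.$ Condition on the slots before stage $i$ and on the presence of
the cluster. By Lemma \ref{faillem} and \eqref{eta},
\begin{equation}
\label{clusterfail}
\Exp\bigl[\theta^{F-qi};\,F<\infty\bigr]\leq4q\eta\leq\tfrac12.
\end{equation}
By Lemma \ref{successlem}, the curve $\beta$ of any box of a surviving
cluster satisfies $d_\beta(X_{-\rho},X_{2\rho})>19M.$ It also lies in
$X_0\cup\dots\cup X_\rho.$ So it is enough to show that these curves fill,
with the required probability.

\subsection{Proof of Theorem \ref{fillthm}}
We construct linearly independent sets $I_0,I_1,\dots,I_\ell\subset H^*,$
with $I_i$ determined by the slots up to $qi.$ Each vector $\xi$ in them
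will be assigned to a cluster, and $F(\xi)$ denotes the failure time of that
cluster. Put $D_i=\dim H-|I_i|,$ and start with $I_0=\emptyset.$

Suppose that $I_{i-1}$ is given. By Lemma \ref{spanlem} we can complete it
to a basis with $D_{i-1}$ \emph{candidates}, each taken from one of the
spaces $A_j(X_{q(i-1)}).$ We make this choice before looking at stage $i.$
A candidate taken from the $j$-th space is \emph{accepted} if stage $i$ has
a cluster at $j,$ and it is then assigned to that cluster. Let $J_i$ be the
set of accepted candidates, and let
\[
I_i=\{\xi\in I_{i-1}\cup J_i:\ F(\xi)>qi\}.
\]
Each candidate is accepted with conditional probability at least
$\epsilon_1,$ so
\begin{equation}
\label{accepted}
\Exp|J_i|\geq\epsilon_1\Exp D_{i-1}.
\end{equation}

We measure progress by the missing dimension together with a charge for
the vectors which are going to be lost:
\[
R_i=\sum_{\substack{\xi\in I_i\\F(\xi)<\infty}}\theta^{F(\xi)-qi},
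\qquad\Phi_i=D_i+R_i.
\]
A vector removed at stage $i$ adds $1$ to $D_i.$ Hence
\[
\Phi_i=D_{i-1}-|J_i|+
\sum_{\substack{\xi\in I_{i-1}\cup J_i\\F(\xi)<\infty}}
\max\bigl(1,\theta^{F(\xi)-qi}\bigr).
\]
If $\xi\in I_{i-1},$ then $F(\xi)\geq q(i-1)+1,$ so its term in this sum is
at most $\theta^{-1}$ times its term in $R_{i-1}.$ If $\xi\in J_i,$ then
$F(\xi)\geq qi,$ and by \eqref{clusterfail} the terms from $J_i$ have total
expectation at most $\frac12\Exp|J_i|.$ Only linearity of expectation is
used here, so dependence between the trials does no harm. With
\eqref{accepted} we obtain
\[
\Exp\Phi_i\leq(1-\epsilon_1/2)\,\Exp D_{i-1}+\theta^{-1}\Exp R_{i-1}
\leq\kappa\,\Exp\Phi_{i-1},
\]
where $\kappa=\max(1-\epsilon_1/2,\theta^{-1})<1.$ By \eqref{dimH} and
Markov's inequality,
\[
\Prob(\Phi_\ell\geq1)\leq2\Delta m\,\kappa^{\lfloor\rho/q\rfloor}.
\]

Suppose that $\Phi_\ell<1.$ Then $D_\ell=R_\ell=0,$ so $I_\ell$ is a basis of
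$H^*$ whose vectors are all assigned to surviving clusters. If a curve
$\alpha$ crossed none of the curves of the boxes of these clusters, then by
Lemma \ref{clusterlem} the whole basis would annihilate $z_\alpha.$ This is
impossible, since $z_\alpha\neq0.$ So these curves fill, and (b) holds at
time $0.$ This proves Theorem \ref{fillthm}, and completes the proof of
Theorem \ref{mainthm}.\qed

\end{document}
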